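\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\prf}{{\em Proof}. }
\newcommand{\qed}{\hspace*{\fill}$\Box$}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\IQ}{{\mathbb Q}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\ko}{{\cal O}}
\newcommand{\ka}{{\cal A}}
\newcommand{\kn}{{\cal N}}
\newcommand{\kg}{{\cal G}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\SSp}{{\rm Sp}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\centerline{\Large\bf Finiteness for compact hyperk\"ahler fourfolds}

\bigskip\bigskip

The following finiteness theorem is due to Huybrechts \cite{H}. Here a hyperk\"ahler manifold is a Riemannian manifold of dimension $4n$ with holonomy $\SSp(n)$.

\bigskip

{\bf Theorem} --- {\it Only finitely many diffeomorphism types of compact hyperk\"ahler manifolds $M$ of dimension $4n$ share the same group $H^2(M,\IZ)$ together with the same form $\alpha\mapsto\int_M\alpha^{2n-2}p_1(M)$.}

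\bigskip

It is expected that nothing but the dimension has to be fixed. Kamenova \cite{Kam} showed that the Fujiki constant and the discriminant of the Beauville--Bogomolov form suffice. For $b_2\geq5$ the expectation is now a theorem. In this range the form has an isotropic vector, so the SYZ conjecture, proved by Engel and Mauri \cite{EM} and by OpenAI \cite{O}, provides a Lagrangian fibration on a deformation. By Engel, Filipazzi, Greer, Mauri and Svaldi \cite[Thm.\ B]{EFGMS}, manifolds with such a fibration form finitely many deformation types in each dimension. This method does not reach $b_2=3$, where the form is definite, nor the anisotropic forms with $b_2=4$.

In this note we remove every hypothesis in the first open dimension.

\bigskip

{\bf Theorem \ref{finite}} --- {\it There are only finitely many diffeomorphism types of compact hyperk\"ahler manifolds of real dimension eight, and only finitely many deformation types of irreducible holomorphic symplectic fourfolds.}

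\bigskip

Guan \cite{G} proved that such a fourfold has $3\leq b_2\leq8$ or $b_2=23$. We show that the values $3$ and $4$ do not occur.

\bigskip

{\bf Theorem \ref{euler}} --- {\it The Euler number of an irreducible holomorphic symplectic fourfold is at least $108$. Equivalently, $b_3\leq4(b_2-5)$. In particular, $b_2\geq5$.}

\bigskip

The bound $108$ is attained by generalized Kummer fourfolds. Fourfolds with $b_2=23$ are of ${\rm K3}^{[2]}$ type \cite{FWZ}, and the introduction of \cite{FWZ} reports an announced classification of all fourfolds with $b_2\geq5$. Granting that announcement, which we do not use, Theorem \ref{euler} shows that there are exactly two deformation types. Our argument is specific to fourfolds, and we do not prove finiteness for $b_2\leq4$ in higher dimensions.

The proof starts from Taylor expansion along the diagonal of $X\times X$, which bounds certain volumes on $\IP(T_X)$ from below. On a very general $X$ these volumes would be given by Chern numbers if $X$ contained no surfaces, and the bound would then fail for Euler number at most $96$. The main work is to control the surfaces. We do this with exact formulae relating their areas, normal bundles and intersection angles.

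The use of the Demailly--P\u aun theorem on $\IP(T_X)$ for very general $X$ goes back to Anella and H\"oring \cite{AH}, and the blow-up of the diagonal was used for K3 surfaces by Gounelas and Ottem \cite{GO}. The formulae for surfaces rest on Kapranov's approach \cite{K} to Rozansky--Witten theory.

\section{Using the diagonal}\label{diag}

Let $X$ be an irreducible holomorphic symplectic fourfold with Euler number $\chi$, and let $\omega$ be a K\"ahler class with $\int\omega^4=1$. We equip $X$ with the corresponding hyperk\"ahler metric and put $\sigma=\omega_J+i\omega_K$. The Beauville--Bogomolov form is scaled so that $\int\alpha^4=q(\alpha)^2$ and $q(\omega)=1$. Then $\int\sigma^2\bar\sigma^2=8/3$. Put $\kappa=\int c_2\omega^2>0$.

Salamon's relation \cite{S} and the divisibility $4|b_3$ (cf.\ \cite{G}) give
\begin{equation}\label{sal}
\chi=48+12b_2-3b_3\in12\IZ.
\end{equation}
Riemann--Roch gives $3\int c_2^2-\chi=2160$, and the Hitchin--Sawon formula \cite{HS} reads $15\kappa^2=7\int c_2^2-4\chi$. Hence
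\begin{equation}\label{hs}
9\kappa^2=3024-\chi,\qquad \int c_2^2=1728-3\kappa^2.
\end{equation}

Let $P=\IP(T_X)$ be the bundle of tangent lines, $\zeta=c_1(\ko_P(1))$, and $h$ the pull-back of $2\omega$. Pull-backs will be omitted from the notation. For $\xi_u=h+u\zeta$ the Segre classes $-c_2$ and $c_2^2-c_4$ yield
\begin{align*}
f(u)&:=\xi_u^7=560u^3-84\kappa u^5+(6\kappa^2-1296)u^7,\\
I(u)&:=8\int_0^uf=1120u^4-112\kappa u^6+(6\kappa^2-1296)u^8.
\end{align*}

We use four facts on real $(1,1)$-classes on a compact K\"ahler manifold of dimension $n$. Subvarieties are irreducible, and positivity on a singular subvariety is tested on a resolution.

\begin{itemize}
\item[(a)] If a path of classes starts at a K\"ahler class, and each member has positive top power on every subvariety, then all members are K\"ahler \cite{DP}.
\item[(b)] A class that is pseudoeffective on every subvariety is nef \cite{P}.
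\item[(c)] The volume of a big class $\xi$ is the supremum of $\alpha^n$ over all decompositions $\xi=\alpha+D$ on modifications, with $\alpha$ K\"ahler and $D$ an effective $\IQ$-divisor. The volume is continuous, and upper semicontinuous under deformations of the manifold and the class \cite{Bo}.
\item[(d)] Nef classes satisfy $(\alpha^j\eta^{n-j})^n\geq(\alpha^n)^j(\eta^n)^{n-j}$ \cite{De}.
\end{itemize}

\begin{proposition}\label{lower}---
If $\xi_1$ is not pseudoeffective, then $8\int_0^1\vol(\xi_u)\,du\geq70$.
\end{proposition}

\prf Since $h$ is nef, no $\xi_u$ with $u\geq1$ is pseudoeffective. Suppose first that $\omega$ is a multiple of an ample class. The blow-up of the diagonal in $X\times X$ has exceptional divisor $P$. The class $L=p_1^*\omega+p_2^*\omega$ satisfies $L^8=\binom84=70$ and $(L-uP)|_P=\xi_u$. The function $\vol(L-uP)$ vanishes for large $u$. While it is positive, its derivative is $-8$ times the restricted volume on $P$ \cite{BFJ}, and this restricted volume is at most $\vol(\xi_u)$. Integration gives the claim.

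In general, approximate $\omega$ by multiples of rational classes and deform $X$ slightly to make them of type $(1,1)$. They are then K\"ahler. On these deformations $\xi_1$ is still not pseudoeffective, by weak compactness of positive currents, and the volumes are uniformly bounded for $0\leq u\leq1$. Conclude by (c) and Fatou's lemma.\qed

\section{Trianalytic surfaces}\label{surf}

A {\it surface} in $X$ will mean the normalization $\iota:S\to X$ of a two-dimensional subvariety that is analytic for all three complex structures $I,J,K$. By Verbitsky \cite{V2}, $S$ is smooth and $\iota$ is a hyperk\"ahler, hence totally geodesic, immersion. Thus $S$ is a K3 surface or a torus, and $\iota^*T_X=T_S\oplus N$ is a parallel decomposition into symplectic bundles. Put
$$a=\int_S\omega^2,\qquad e=c_2(S)\in\{0,24\},\qquad k=c_2(N)\geq0.$$
We call $S$ {\it split} if the closure of the holonomy group of $N$ has a circle as identity component. Then $N=M\oplus M^{-1}$ on an \'etale cover.

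Let $S,S'$ be surfaces, possibly equal. If distinct points $p\in S$ and $p'\in S'$ have the same image, their tangent spaces are distinct quaternionic lines, because both branches are totally geodesic. So the branches meet transversally, at an angle $\phi\in(0,\pi/2]$. Summing over all such ordered pairs, define
$$W(S,S')=\sum_{(p,p')}\frac1{\sin^2\phi}.$$

The curvature of $X$ is a $\bar\partial$-closed $(0,1)$-form $R$ with values in $S^3\Omega_X$. Let $(\ ,\ )$ be the complete contraction of cubic forms by $\sigma^{-1}$. We scale it so that $(R,R)$ is the contraction of the Chern form $c_2$ with $\sigma^{-1}$, that is, $(R,R)\wedge\sigma^2/2=c_2\wedge\sigma$. Decompose $\iota^*R=R_0+R_2+R_3$ by the degree in $N^*$. There is no term of degree one, since $S$ is totally geodesic. Put
$$\Theta=\int_S\sigma\wedge(R_3,R_3).$$

\begin{proposition}\label{formulae}---
The following relations hold.
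\begin{itemize}
\item[\rm(i)] $\Theta\geq0$ and $3\kappa a=e+3k+\Theta$.
\item[\rm(ii)] $W(S,S')=3aa'$ if $S\neq S'$.
\item[\rm(iii)] $W(S,S)=3a^2-k/3-\Theta/12$.
\item[\rm(iv)] $\Theta\geq2k$ if $S$ is split.
\end{itemize}
\end{proposition}

\prf (i) The group $H^2(X,\ko)$ is spanned by $\bar\sigma$, and $\int c_2\sigma\bar\sigma=2\kappa$. So $(R,R)$ has class $\frac32\kappa\bar\sigma$. Since $\int_S\sigma\bar\sigma=2a$, we get $\int_S\sigma\wedge(R,R)=3\kappa a$. The components $R_0$ and $R_2$ are the curvatures of $T_S$ and $N$. They contribute $e$ and $3k$, where the factor $3$ counts the positions of the tangential index.

The curvature tensor, viewed in $S^4\Omega_X$, is real for the quaternionic structure $j$. Thus $R(\overline{jv})=\pm jR(\bar v)$ for $v\in T_S$. If $R'$ is the component of $\iota^*R$ in a $j$-stable orthogonal summand, it follows that $\sigma\wedge(R',R')$ is a universal multiple of $|R'|^2$ times the volume form. The multiple is positive because $\kappa a>0$. Hence $\Theta\geq0$.

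\smallskip

(ii) The form $\sigma$ defines a generator of ${\rm Ext}^2(\iota_*\ko_S,\ko_X)=H^0(S,\det N)$. Its image $\delta\in H^2(X,\ko)$, suitably normalized, satisfies $\int\delta\,\sigma^2\bar\sigma/2=\int_S\sigma\bar\sigma$. Hence $\delta=\frac32a\bar\sigma$, and
\begin{equation}\label{delta}
\int_{S'}\sigma\wedge\delta=3aa'
\end{equation}
for every surface $S'$, including $S$.

By construction $\delta$ comes from cohomology with supports in $\iota(S)$. Along a branch $y_1=y_2=0$ with $dy_1\wedge dy_2=\sigma|_N$, it is the residue class whose product with $dy_1\wedge dy_2$ is the fundamental class. On the tangent space of a branch meeting it at angle $\phi$ one has $dy_1\wedge dy_2=\sin^2\phi\cdot\sigma$. So this intersection contributes $1/\sin^2\phi$ to (\ref{delta}), which proves (ii).

\smallskip

(iii) Extend $\iota$ to a local biholomorphism $U\to X$ on a tubular neighbourhood of $S$. The preimage of $\iota(S)$ consists of $S$ and finitely many transversal discs. Therefore
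$$3a^2=W(S,S)+\int_S\sigma\wedge\delta_U,$$
where $\delta_U$ is the analogous class for the embedding $S\subset U$. We first show that the last term equals $c'k+c''\Theta$ for universal constants $c',c''$.

It can be computed from the class of $S\times S$ on the formal neighbourhood of the diagonal $S\subset S\times U$. By \cite[\S2]{K}, the structure sheaf of this neighbourhood is resolved by
$$\ka=\ka_S^{0,\bullet}\bigl(\widehat{\rm Sym}(\Omega_S\oplus N^*)\bigr),\qquad D=\bar\partial+V_2+V_3+\cdots.$$
Here $V_m$ is a $(0,1)$-form with values in fibrewise vector fields of degree $m$, given by a universal multiple of $\nabla^{m-2}R$. Let $x$ and $y$ be the fibre coordinates on $T_S$ and $N$. The ideal of $S\times S$ is generated by $y$, as $S$ is totally geodesic.

Thus $Dy=-Ay$ for an ${\rm End}(N)$-valued form $A=A_1+A_2+\cdots$, graded by degree in $(x,y)$. At $y=0$ it is given by the curvature of $N$ and its derivatives, so it is traceless there. By adding a term $v\otimes(y\wedge\cdot)$ we make $A$ traceless. We can take $A_m$ to depend linearly and ${\rm SL}_2\times{\rm SL}_2$-equivariantly on $V_{m+1}$. The curvature of $D+A$ on $\ka\otimes N$ is traceless and kills $y$, so
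$$(D+A)^2=\varphi\,y\otimes(y\wedge\cdot)$$
for some $\varphi\in\ka^2$, and $D\varphi=0$ by the Bianchi identity.

Consider the Koszul complex $\ka\epsilon_2\to\ka\otimes N\to\ka\epsilon_0$ of $y$. Add to its differential the operators $D$ and $D+A$ and the map $\epsilon_0\mapsto\mp\varphi y$. The result has square zero and resolves $\ka/(y)$. The section $1$ is represented by $\epsilon_0\pm\varphi\epsilon_2$, and the projection onto $\ka\epsilon_2$ represents the generator of ${\rm Ext}^2$. Up to a universal factor, $\delta_U|_S$ is therefore represented by $\varphi|_{x=y=0}$.

This form is read off from the quadratic part $\bar\partial A_2+V_2(A_1)+A_1^2$ of the curvature at $x=0$. Modulo exact forms it is an invariant quadratic expression in $R_2$ and $R_3$; the component $R_0$ does not enter at $x=0$. The representations $\Omega_S\otimes S^2N^*$ and $S^3N^*$ are irreducible, self-dual and non-isomorphic. So the expression is a universal combination of $(R_2,R_2)$ and $(R_3,R_3)$, as claimed.

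We determine $c'$ and $c''$ on the variety of lines of a cubic fourfold \cite{BD}. If $g$ and $c$ are the first and second Chern classes of the dual tautological bundle, then $g^4=108$, $c_2(X)=5g^2-8c$ and $\kappa=10\sqrt3$. A surface fixed pointwise by a symplectic automorphism preserving $g$ is trianalytic. We use two such surfaces (cf.\ \cite{C,Na}).

The involution of the cubic $x_0^2L_1+x_0x_1L_2+x_1^2L_3+G$, with $L_i$ and $G$ forms in $x_2,\ldots,x_5$, fixes a K3 surface of lines. It is the intersection of divisors of bidegrees $(2,1)$ and $(0,3)$ in $\IP^1\times\IP^3$. On it $g^2=12$ and $c=3$. Hence $3a^2=4$, $k=12$, and $\Theta=0$ by (i).

For the cubic $G_1(x_0,x_1,x_2)+G_2(x_3,x_4,x_5)$, multiplication of $x_0,x_1,x_2$ by a third root of unity fixes the product of the two plane cubics. On it $g^2=18$ and $c=9$. Hence $3a^2=9$, $k=18$, and $\Theta=36$ by (i).

Both surfaces are embedded, so $c'=1/3$ and $c''=1/12$.

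\smallskip

(iv) Pass to the \'etale cover and take coordinates $y_1,y_2$ on $M\oplus M^{-1}$. Write $\Theta=\Theta_3+\Theta_1$, where $\Theta_3$ comes from the monomials $y_1^3,y_2^3$ and $\Theta_1$ from $y_1^2y_2,y_1y_2^2$. Both are non-negative, as in (i).

The fibrewise Poisson bracket $\{R,R\}$ is $\bar\partial$-exact \cite{K}. Integrate its $y_1^2y_2^2$-component against $\sigma$. Since $R_2$ is divisible by $y_1y_2$, it contributes a universal multiple of $k$. For $R_3$, note that
$$\{y_1^3,y_2^3\}=3\{y_1^2y_2,y_1y_2^2\},\qquad (y_1^3,y_2^3)=-3(y_1^2y_2,y_1y_2^2).$$
So $R_3$ contributes a non-zero multiple of $\Theta_3-\Theta_1$, and this difference is a universal multiple of $k$. The second example above is split, and $\Theta_1=0$ there by the symmetry of order three. Therefore
\begin{equation}\label{jac}
\Theta_3-\Theta_1=2k,
\end{equation}
which implies (iv).\qed

\section{Surfaces when the Euler number is small}\label{small}

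From now on we assume $\chi\leq96$, so that $\kappa>18$, and work towards a contradiction.

Deform $X$ so that its period lies on no rational quadric other than $q=0$. Then $X$ has no non-zero rational classes of type $(1,1)$ or $(3,3)$, hence no divisors and no curves. For a two-dimensional subvariety $S$, the rational quadratic form $\int_S\alpha^2$ vanishes at $\sigma$ and so equals $a\,q(\alpha)$. By Wirtinger's inequality $S$ is trianalytic (cf.\ \cite{V1}). Evaluating on a rational class shows that $\kappa a\in\IQ$.

\begin{lemma}\label{k3}---
Let $S$ be a K3 surface in $X$. Then $a\geq0.9$ if $\chi\neq84$, and $a^2\geq20/27$ if $\chi=84$.
\end{lemma}

\prf The number $W(S,S)$ is zero or at least $2$. If $N$ has a non-zero section, the section is parallel and $N$ is trivial. Then $k=0$, and $\Theta=0$ because $H^1(S,\ko)=0$. Proposition \ref{formulae} gives $W(S,S)=192/\kappa^2\in(0,1)$, which is impossible. So $h^0(N)=h^2(N)=0$, and Riemann--Roch gives $k\geq4$.

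Suppose $a<0.9$. By (iii) we have $W(S,S)=0$, $k\leq7$ and $a\geq\sqrt k/3$. Eliminating $\Theta$ from (i) and (iii) gives
\begin{equation}\label{quad}
36a^2-3\kappa a+24-k=0.
\end{equation}
Since $\kappa>18$, the value of the left side at $a=\sqrt k/3$ is less than $3(\sqrt k-2)(\sqrt k-4)\leq0$. So $a$ is the larger root. The value at $a=0.9$ is less than $4.56-k$, which forces $k=4$. Hence
$$72a=\sqrt{3024-\chi}+\sqrt{144-\chi},$$
and $a<0.9$ implies $\chi\geq48$. As $\kappa a$ is rational, $(3024-\chi)(144-\chi)/144$ is a square. Its values for $\chi=48,60,72,84,96$ are $1984$, $1729$, $1476$, $1225$, $976$. Thus $\chi=84$, and then $a^2=20/27$.\qed

\bigskip

We fix constants for the two cases:
$$\begin{array}{c|ccccc}
&u_1&\rho_0&\rho_1&B&\bar\nu\\ \hline
\chi\neq84&2/3&8.9&11&2.77&0.172\\
\chi=84&0.6545&9.3&10.845&3.12&0.113
\end{array}$$
By the lemma, $e/3\leq\rho_0a$ for every surface. A split surface is called {\it bad} if $\rho:=k/a>\rho_0$.

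\begin{lemma}\label{bad}---
One has $\kappa^2\leq360$. There are only finitely many bad surfaces $S_i$. They satisfy
$$\rho_i\leq\rho_1,\qquad k_i>13,\qquad \sum a_i(\rho_i-\rho_0)\leq B(\rho_1-\rho_0),$$
and $S_i$ has at most $1.3a_i$ branches through any point. If $\chi=84$, then also $\sum a_i\leq15.4$.
\end{lemma}

\prf Let $z$ be a real $(2,2)$-class with $\int z\alpha^2=C(z)q(\alpha)$. Its projection to $S^2H^2$ is a multiple of the dual of $q$ and has square $\frac{3b_2}{b_2+2}C(z)^2$. The remainder is primitive. By the Hodge--Riemann relations, the form $\int zz'-\gamma C(z)C(z')$ is positive semi-definite on such classes for $\gamma=9/5$. If $\chi=96$, then $b_2\geq4$ by (\ref{sal}), and we take $\gamma=2$ instead. The square of $c_2$ for this form is $c=1728-(3+\gamma)\kappa^2$. In particular $\kappa^2\leq360$.

Take a finite non-empty set of bad surfaces. Let $z$ be the sum of their classes and put
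$$A=\sum a_i,\qquad \bar\rho=\frac{3\kappa A-\sum e_i}{5A}\leq\frac{3\kappa}5.$$
By (i) and (iv), $\sum k_i\leq\bar\rho A$, and so $\int c_2z=\sum(e_i+k_i)\leq(3\kappa-4\bar\rho)A$. By (ii)--(iv),
$$\int z^2\leq\sum k_i+\sum_{i,j}W(S_i,S_j)\leq3A^2+\bar\rho A/2.$$
The Cauchy--Schwarz inequality for $z$ and $c_2$ now gives
\begin{equation}\label{cs}
A\left[\bigl(4\bar\rho-(3-\gamma)\kappa\bigr)^2-(3-\gamma)c\right]\leq c\bar\rho/2.
\end{equation}
For fixed $\bar\rho\leq11.4$ and $\kappa\geq18$, the bracket increases with $\kappa$ and $c$ decreases. Put $w=\bar\rho-\rho_0>0$, so that $\sum a_i(\rho_i-\rho_0)\leq Aw$.

If $\chi\leq72$, substitute $\kappa^2=328$ in (\ref{cs}). This yields
$$A(7.9+110.9w+16w^2)\leq683.6+76.8w,$$
and for $\chi=96$ the inequality (\ref{cs}) is stronger still. So $A$ is bounded and $Aw\leq5.8$. If $\chi=84$, then $w\leq1.545$ and
$$A(48.5+124w+16w^2)\leq744+80w,$$
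so $A\leq15.4$ and $Aw\leq4.82$. This gives the stated sums.

By (iii) and (iv), each bad surface has $a\geq\rho/6>1.48$. This proves finiteness and $k>13$. For $\chi=84$ we have $\rho\leq3\kappa/5<\rho_1$. In the other case, suppose that $\rho>11$. Then $\kappa>55/3$, and (\ref{cs}) for this single surface gives $a<1.83<\rho/6$, a contradiction.

Finally, let $b$ branches of a bad surface pass through a point, and let $\pi_1,\ldots,\pi_b$ be the orthogonal projections onto their tangent spaces. We have ${\rm tr}(\pi_l\pi_m)=2\cos^2\phi_{lm}$ and ${\rm tr}\bigl((\sum\pi_l)^2\bigr)\geq b^2$. So $\sum_{l\neq m}\sin^2\phi_{lm}\leq b^2/2$, and by Cauchy--Schwarz
$$2(b-1)^2\leq W(S,S)\leq3a^2-k/2\leq3(a-0.74)^2.$$
Hence $b\leq1.3a$.\qed

\section{A K\"ahler class on a blow-up}\label{nef}

For a split surface $S$, the invariant lines of $N$ form an \'etale double cover $Y\to S$, possibly disconnected. Distinct branches of surfaces through a point have transversal normal spaces. So the $Y_i$ belonging to the bad surfaces are disjoint submanifolds of $P$. Let $\tilde P\to P$ be their blow-up, with exceptional divisors $F_i$. Put
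$$\lambda_i=\frac12-\sqrt{\frac{\rho_0}{\rho_i}-\frac34},\qquad \nu_i=\lambda_iu_1,\qquad \eta=\xi_{u_1}-\sum\nu_iF_i.$$
Thus $\rho_i(1-\lambda_i+\lambda_i^2)=\rho_0$, $\lambda_i\leq0.26$ and $\nu_i\leq\bar\nu$. As a function of $\rho_i\in[\rho_0,\rho_1]$, the number $\lambda_i$ is convex and vanishes at $\rho_0$. Lemma \ref{bad} therefore gives
\begin{equation}\label{sums}
\sum a_i\nu_i^j\leq B\bar\nu^j\qquad(j\geq1).
\end{equation}

To show that $\eta$ is K\"ahler, we first describe the subvarieties that occur. Every line bundle on $X$, on a surface $S$, or on an \'etale cover of $S$ has degree zero. For surfaces this holds because the push-forward of its first Chern class is a rational $(3,3)$-class. Hence a saturated subsheaf of a Hermite--Einstein bundle of degree zero is a parallel subbundle \cite[V.8]{Ko}.

Applied to homogeneous ideals, this shows that a subvariety of $P$ dominating $X$ is invariant under parallel transport. It equals $P$, as $\SSp(2)$ is transitive on $\IP^3$. Now let $Q\to S$ be one of the bundles
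$$P_S=\IP(T_S\oplus N),\qquad {\rm Bl}_YP_S,\qquad \IP(T_S)\times_S\IP(N).$$
In the same way, a subvariety $V\subset Q$ dominating $S$ is a fibre bundle whose fibre is invariant under holonomy.

For a bundle $\kg$ on an \'etale cover of $S$, let $\mu(\kg)$ be $-2\,{\rm ch}_2(\kg)/{\rm rk}(\kg)$ divided by the degree of the cover. On a suitable cover, the closed holonomy group of $T_S\oplus N$ is either a product or the diagonal $\SSp(1)$. In the latter case $N\cong T_S$ and $e=k=24$. Up to terms linear in $i$ and $j$, an irreducible summand $\kg$ of $S^i\Omega_S\otimes S^jN^*$ thus has
\begin{equation}\label{mu}
\mu(\kg)\leq\begin{cases}
ei^2/3+kl^2&\text{if $S$ is split and $\kg\subset S^i\Omega_S\otimes M^l$, $|l|\leq j$,}\\
8(i+j)^2&\text{in the diagonal case,}\\
ei^2/3+kj^2/3&\text{otherwise.}
\end{cases}
\end{equation}

Let $\theta$ be a relatively ample rational combination of the tautological and exceptional classes on $Q$. Suppose that all irreducible summands of the direct image of $\ko(m\theta)$ have $\mu\leq\tau m^2+O(m)$. If the fibre of $V$ has dimension $r$ and $\theta$-degree $d$, then
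\begin{equation}\label{horiz}
(th+\theta)^{r+2}\cdot V\geq\binom{r+2}2\,d\,(4at^2-\tau).
\end{equation}
Indeed, $h\theta^{r+1}\cdot V=0$ since line bundles on $S$ have degree zero. For large divisible $m$, the direct image of $\ko_V(m\theta)$ is a sum of such summands. Its rank and ${\rm ch}_2$ have leading terms $dm^r/r!$ and $(\theta^{r+2}\cdot V)m^{r+2}/(r+2)!$, which gives (\ref{horiz}). Real $\theta$ are handled by continuity.

\begin{lemma}\label{exc}---
Let $S$ be a bad surface and $F$ its exceptional divisor. If $0<\nu\leq u/2$ and $\rho(u^2-u\nu+\nu^2)\leq4$, then $\xi_u-\nu F$ is nef on $F$. Moreover,
\begin{equation}\label{numbers}
\begin{gathered}
(-F)^5\xi_u\xi_v=-2(4a-kuv),\\
(-F)^6\xi_u=-8ku,\qquad(-F)^7=24k+2e
\end{gathered}
\end{equation}
for all $u,v$, while $F,\ldots,F^4$ pair to zero with classes from $P$.
\end{lemma}

\prf Put $M=\ko_P(1)|_Y$. On $Y$ we have $h^2=8a$, $hM=0$ and $M^2=-2k$. The conormal bundle of $Y$ is an extension
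$$0\to M^{-1}\oplus M\to\kn^*\to M^{-2}\oplus(\Omega_Y\otimes M^{-1})\to0,$$
whose Segre classes give (\ref{numbers}). In particular, $\kn^*$ has a filtration with quotients $M^{-1}$, $\kg$ and $\Omega_Y\otimes M^{-1}$, where
$$0\to M\to\kg\to M^{-2}\to0.$$
The extension class of $T_{P/X}\to T_P\to T_X$ is given by the curvature. So the class of $\kg$ is the component of $R_3$ in $H^1(Y,M^3)$. It is non-zero on each component of $Y$, because $\Theta_3>0$ by (\ref{jac}).

Nefness of twisted bundles is preserved by extensions; this follows from (b) by linear projection. So it suffices to show that $h+uM+\nu c_1(\ko(1))$ is nef on the bundle of quotient lines of each of the three pieces. We apply (a) to the path obtained by replacing $h$ by $th$, $t>1$. Recall that $Y$ contains no curves.

For the first and third piece, the calculation giving (\ref{horiz}) reduces this to $k(u-\nu)^2+e\nu^2/3\leq4a$. This holds because $e/3\leq k$.

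For $\kg$, the only multisection over a component of $Y$ is the section defined by $M^{-2}$. Any other would be disjoint from it, since there are no curves, and its fibrewise average would split $\kg$. The conditions for this section and for the whole bundle are
$$k(u-2\nu)^2\leq4a,\qquad k(u^2-u\nu+\nu^2)\leq4a.$$
Both hold by assumption.\qed

\begin{proposition}\label{kahler}---
The class $\eta$ is K\"ahler. One has $\eta^7\geq f(u_1)-0.031$, and $\eta^7\geq f(u_1)-0.003$ if $\chi=84$.
\end{proposition}

\prf Put $m_0=4-\rho_0u_1^2>0$. By (\ref{sums}) and (\ref{numbers}),
$$f(u_1)-\eta^7\leq B\bar\nu^5(42m_0+56\rho_1u_1\bar\nu),$$
which gives the two estimates. Write $\eta=h+\theta$. We apply (a) to $th+\theta$ for $t\geq1$, and distinguish subvarieties $V$ by their image in $X$.

{\it Points.} A fibre of $\tilde P\to X$ consists of copies of $\IP^4$, on which $\theta$ is ample, and of $\IP^3$ blown up in pairs of points on disjoint lines, one pair for each branch of a bad surface. The weights $\nu_i$ of these branches have sum at most $1.3B\bar\nu<u_1$. Using the planes through these lines, one sees that $\theta$ is non-negative on all curves other than the lines. On the lines it has degree $u_1-2\nu_i>0$. The inequalities are strict, so $\theta$ is ample on the fibres. In particular $th+\theta$ is K\"ahler for $t\gg0$.

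{\it All of $X$.} Then $V=\tilde P$. The function $f(u)/u^3$ decreases on $(0,u_1]$ and $f(u_1)>4$. Hence
$$(th+\theta)^7\geq t^4f(u_1)-168t^2B\bar\nu^5-0.031>0.$$

{\it A surface $S$.} By Lemma \ref{exc} and $m_0>0$, the class $t_0h+\theta$ is nef on $F_i$ for some $t_0<1$. So $th+\theta$ is K\"ahler on $F_i$ for $t\geq1$. We may therefore assume that $V$ is the strict transform of a subvariety $V'$ of $P_S$, or of ${\rm Bl}_YP_S$ if $S$ is bad. Let $r$ and $d$ be the dimension and degree of its fibre. Put $\lambda=\lambda_i$ if $S=S_i$, and $\lambda=0$ if $S$ is not bad.

The remaining centres of the blow-up pull back to a finite reduced set $\Gamma\subset P_S$, disjoint from $\IP(N)$. Write $\nu_y$ for the weight at $y\in\Gamma$. By Proposition \ref{formulae}, at most $6aa_i$ of these points come from $S_i$. Thus
$$\sum_{y\in\Gamma}\nu_y^j\leq6aB\bar\nu^j.$$
Blowing up $\Gamma$ lowers the top power on $V'$ by $\sum{\rm mult}_y(V')\nu_y^{r+2}$.

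If $r=0$, then $V'$ is given by a parallel line on an \'etale cover of $S$. Either this line is flat, and the top power on $V$ is at least $da(4-6B\bar\nu^2)>0$. Or $S$ is split and not bad, and $V'\subset Y$. Then $V'$ misses $\Gamma$, and the top power is at least $d(4a-ku_1^2)>0$.

Let $r\geq1$. We claim that (\ref{horiz}) holds for $V'$ with $\tau=\rho_0au_1^2(1-\lambda/2)$. If $S$ is not bad, this follows from (\ref{mu}), since $e/3\leq\rho_0a$ and $k/3\leq\kappa a/3\leq\rho_0a$, and $k\leq\rho_0a$ in the split case. If $S$ is bad, the summands $S^i\Omega_S\otimes M^l$ satisfy $i+|l|\leq mu_1$ and $|l|\leq mu_1(1-\lambda)$. As $e/3\leq0.62k$ and $\lambda\leq0.26$, the claim follows from
$$\max\{0.62,\ (1-\lambda)^2+\lambda^2\}\leq(1-\lambda+\lambda^2)(1-\lambda/2).$$
So the top power on $V'$ is at least $3da(m_0+1.9\lambda)\geq3dam_0/(1-2\lambda)$.

The class on a fibre of $P_S$, respectively ${\rm Bl}_YP_S$, has Seshadri constant at least $u_1(1-2\lambda)>\bar\nu$ at $y$. Hence ${\rm mult}_y(V')\leq d/(u_1(1-2\lambda))^r$, and the loss is at most $6daB\bar\nu^3/(u_1(1-2\lambda))$. It remains to check that $m_0u_1>2B\bar\nu^3$. The two sides are $0.0296\ldots$ and $0.0281\ldots$ for $\chi\neq84$, and $0.0105\ldots$ and $0.0090\ldots$ for $\chi=84$.\qed

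\section{The Euler number and finiteness}

We now bound $\vol(\xi_u)$ from above. The following two lemmas will be used with $s=0$ and $s=3$.

\begin{lemma}\label{vogel}---
Let $\eta$ be a nef class on a compact K\"ahler manifold $Z$, and let $\beta$ be pseudoeffective on all subvarieties of dimension greater than $s$. Let $g:T\to Z$ be holomorphic, with $T$ a compact K\"ahler manifold of dimension $p+s+r$. Then $g^*(\beta^p\eta^s)\alpha_1\cdots\alpha_r\geq0$ for all nef classes $\alpha_i$ on $T$.
\end{lemma}

\prf After adding a small K\"ahler class, we may assume that $\beta$ is big on these subvarieties. Use induction on $p$, the case $p=0$ being clear. If $\dim g(T)<p+s$, the product vanishes. Otherwise $\beta$ is big on $g(T)$. On a modification of $T$, the class $g^*\beta$ is then the sum of a nef class and an effective divisor. Substitute this for one factor, and apply the induction hypothesis to the modification and to resolutions of the components of the divisor.\qed

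\begin{lemma}\label{compare}---
Let $\xi=\xi_u$ be big and $\xi'=\xi-\sum\nu_i'F_i$ with rational $\nu_i'>0$. Suppose that $\xi'$ is nef on each $F_i$ and pseudoeffective on all proper subvarieties of $\tilde P$ of dimension greater than $s$. Let $c\geq0$ satisfy $4(1+c)^2\geq\rho_1u^2$, and put $p=7-s$. Then every decomposition $\xi=\alpha+D$ as in {\rm(c)} satisfies
$$\alpha^p\eta^s\leq\xi^p\eta^s+pc\,h(\xi^{p-1}-\xi'^{\,p-1})\eta^s+\binom p2c^2h^2(\xi^{p-2}-\xi'^{\,p-2})\eta^s.$$
\end{lemma}

\prf Put $G=\sum\nu_i'F_i$. Since $-D$ is relatively ample, $mD$ is cut out by an ideal $\mathfrak a$ on $P$ for sufficiently divisible $m$. Let $Z\to\tilde P$ be a principalization of $\mathfrak a\ko_{\tilde P}+\ko(-mG)$ which is an isomorphism away from $G$. Let $mD_0$ be the resulting divisor and $\beta=\xi-D_0$. On a common modification,
$$\beta=\alpha+D_1=\xi'+D_2,$$
where $D_1=D-D_0$ and $D_2=G-D_0$ are effective and disjoint. No subvariety lies in both. So $\beta$ is pseudoeffective on all subvarieties of $Z$ that lie over $G$ or have dimension greater than $s$. Lemma \ref{vogel}, applied to the components of $D_1$, gives
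$$\beta^p\eta^s-\alpha^p\eta^s=\sum_jD_1\beta^j\alpha^{p-1-j}\eta^s\geq0.$$

By (b), $\beta$ is nef on all divisors over $G$. So are $\xi'$ and $\xi+ch$, the latter because it is nef on each $Y_i$. The same factorization, with $D_0$ and $D_2$ in place of $D_1$, gives
$$(\beta+ch)^p\eta^s\leq(\xi+ch)^p\eta^s,\qquad h^j\beta^{p-j}\eta^s\geq h^j\xi'^{\,p-j}\eta^s.$$
Expand the first inequality in powers of $c$ and insert the second. The terms with $j\geq3$ vanish, since $h^3G=0$.\qed

\begin{theorem}\label{euler}---
The Euler number of an irreducible holomorphic symplectic fourfold is at least $108$. Equivalently, $b_3\leq4(b_2-5)$. In particular, $b_2\geq5$.
\end{theorem}

\prf By (\ref{sal}) it suffices to exclude $\chi\leq96$. We keep the notation of Sections \ref{small} and \ref{nef} and contradict Proposition \ref{lower}.

\smallskip

{\it The range $u\leq u_1$.} With $\nu_i'=\lambda_iu\leq\nu_i$, the class $\xi'$ is a positive multiple of $\eta$ plus a non-negative multiple of $h$, so it is K\"ahler. After rational approximation, Lemma \ref{compare} applies with $s=0$ and $c=\max\{0,u\sqrt{\rho_1}/2-1\}$. By (\ref{numbers}) it gives
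$$\vol(\xi_u)\leq f(u)+(336c+168c^2)\sum a_i\nu_i^5\leq f(u)+42B\bar\nu^5\max\{0,\rho_1u^2-4\}.$$
The integral of the last maximum over $[0,u_1]$ is less than $0.028$ if $\chi\neq84$, and less than $0.016$ if $\chi=84$. Therefore
\begin{equation}\label{head}
8\int_0^{u_1}\vol(\xi_u)\,du\leq I(u_1)+0.004.
\end{equation}
In the remaining range write $u=u_1+\Delta$.

\smallskip

{\it The case $\chi\neq84$.} Here $u_1=2/3$ and $976/3\leq\kappa^2\leq360$. The values at $u_1$ for the two extreme $\kappa$ are
$$\begin{array}{c|ccc}
\kappa^2&I&f&-f'\\ \hline
976/3&69.479\ldots&4.799\ldots&346.59\ldots\\
360&68.385\ldots&6.612\ldots&296.48\ldots
\end{array}$$
and $f$ and $f'$ are monotone in $\kappa$ in between. For $u\leq0.83$, (\ref{sums}) and (\ref{numbers}) give
$$\xi_u\eta^6\leq f+f'\Delta/7+12B\bar\nu^5(\rho_1uu_1-4)\leq f+0.011+f'\Delta/7.$$
The right side is negative at $u=0.83$. So $\xi_u$ is not pseudoeffective for $u\geq0.83$. Where $\xi_u$ is big, (c) and (d) give $\vol(\xi_u)\leq(\xi_u\eta^6)^7/(\eta^7)^6$. Integrating, and using Proposition \ref{kahler} and (\ref{head}), we obtain
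\begin{align*}
8\int_0^1\vol(\xi_u)\,du&\leq I+0.004+\frac{7(f+0.011)^8}{|f'|\,(f-0.031)^6}\\
&\leq I+0.004+7.42\,\frac{f^2}{|f'|}.
\end{align*}
As functions of $\kappa$, both $I$ and $f$ are convex and $|f'|$ is concave. So the last expression is convex. Its values at the two ends are less than $69.98$ and $69.49$. This contradicts Proposition \ref{lower}.

\smallskip

{\it The case $\chi=84$.} Here $\kappa^2=980/3$. We use Lemma \ref{compare} with $s=3$. Choose rational numbers $n_i$ slightly larger than
$$0.35-\sqrt{4/\rho_i-0.3675}.$$
On $[\rho_0,\rho_1]$ this function of $\rho_i$ is positive and convex, with end values less than $0.1$ and $0.314$. By Lemma \ref{bad} we may therefore assume
$$n_i\leq0.314,\qquad \sum a_in_i^2\leq15.4\cdot0.1^2+3.12\cdot0.314^2<0.47.$$
By Lemma \ref{exc}, $\xi''=\xi_{0.7}-\sum n_iF_i$ is nef on each $F_i$. We claim that it is pseudoeffective on all proper subvarieties of dimension at least four. It is enough to consider strict transforms of subvarieties of some $P_S$.

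Blow up $S$ at the points $p$ below $\Gamma$, with exceptional curves $E_p$. Let $n_p$ be the largest $n_i$ belonging to a point of $\Gamma$ over $p$. By Proposition \ref{formulae}, $\sum n_p^2\leq3a\sum a_in_i^2<1.41a$. On the pull-back of $\IP(T_S)\times_S\IP(N)$ to this blow-up consider
$$\psi=h-\sum n_pE_p+0.35(\zeta_T+\zeta_N),$$
where $\zeta_T,\zeta_N$ are the two tautological classes. This class is relatively ample over $S$. By (\ref{mu}) and Proposition \ref{formulae} (i), we may take
$$\tau=0.35^2(e/3+k)\leq0.35^2\kappa a<2.22a$$
in (\ref{horiz}). The blow-up replaces $4at^2$ there by $4at^2-\sum n_p^2>2.59a$. Thus $\psi$ is K\"ahler by (a).

Resolve the projections of $P_S$ to $\IP(T_S)$ and $\IP(N)$. On a common modification, $\xi''-\psi$ is the class of an effective divisor. Indeed, if $S=S_i$, then $Y_i\subset\IP(N)$ and $n_i\leq0.35$, and the points of $\Gamma$ are accounted for by the $n_pE_p$. This divisor lies over the union of $\IP(T_S)$, $\IP(N)$ and finitely many fibres, which has dimension three. The claim follows.

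For rational $u\in[u_1,0.7]$, Lemma \ref{compare} now applies to
$$\xi'=\frac u{0.7}\xi''+\Bigl(1-\frac u{0.7}\Bigr)h,\qquad c=1.6466u-1\leq0.153.$$
By (\ref{sums}) and (\ref{numbers}), its two correction terms add up to at most
$$\sum a_i\nu_i^2n_i^2\bigl(96c(\nu_i+n_i)+48c^2\nu_i\bigr)\leq0.165c\leq0.0129+0.28\Delta.$$
The main term is
$$\xi_u^4\eta^3=\xi_u^4\xi_{u_1}^3=\sum_{j=0}^4\frac{\binom4j}{\binom7j}\frac{f^{(j)}(u_1)}{j!}\Delta^j\leq8.8286-175.96\Delta-423\Delta^2.$$
With $z=\Delta/0.0454$ we obtain
$$\alpha^4\eta^3\leq8.842\,(1-z)(1+0.1z).$$
The right side is negative at $u=0.7$. So $\xi_{0.7}$ is not big, and $\xi_u$ is not pseudoeffective for $u>0.7$. By Proposition \ref{kahler}, $\eta^7\geq8.825$. Thus (c) and (d) give
$$\vol(\xi_u)\leq8.855\,(1-z)^{7/4}(1+0.175z+0.0066z^2)$$
for $0\leq z\leq1$, and the volume vanishes for $z>1$. The integral of $(1-z)^{7/4}(1+0.175z+0.0066z^2)$ over $[0,1]$ is
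$$\frac4{11}+0.175\cdot\frac{16}{165}+0.0066\cdot\frac{128}{3135}<0.381.$$
Finally $I(u_1)<68.759$. With (\ref{head}) we get
$$8\int_0^1\vol(\xi_u)\,du<68.763+8\cdot8.855\cdot0.0454\cdot0.381<69.99,$$
again contradicting Proposition \ref{lower}.\qed

\begin{theorem}\label{finite}---
There are only finitely many diffeomorphism types of compact hyperk\"ahler manifolds of real dimension eight, and only finitely many deformation types of irreducible holomorphic symplectic fourfolds.
\end{theorem}

\prf By Theorem \ref{euler}, every irreducible holomorphic symplectic fourfold has $b_2\geq5$. As recalled in the introduction, such manifolds form finitely many deformation types \cite{EFGMS,EM,O}. Every compact hyperk\"ahler manifold of real dimension eight underlies one of them, and deformation equivalent manifolds are diffeomorphic.\qed

\bigskip

{\bf Remark} --- For $\chi=108$ one has $\kappa=18$, and the smaller root $a=2/3$ of (\ref{quad}) with $k=4$ becomes admissible. These are the invariants of the $81$ K3 surfaces on a generalized Kummer fourfold studied in \cite{HT}. So the argument stops exactly where it must.

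In higher dimensions the inequality of Proposition \ref{lower} has an obvious analogue. What is missing there is a substitute for (\ref{sal}) that turns bounds on Chern numbers into a lower bound on $b_2$.

\end{document}
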